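\documentclass[12pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bof}{\mathbf{f}}
\newcommand{\bog}{\mathbf{g}}
\newcommand{\boh}{\mathbf{h}}
\newcommand{\bod}{\mathbf{d}}
\DeclareMathOperator*{\Res}{Res}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\im}{Im}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defin}[thm]{Definition}

\begin{document}

\title{Gabor Superframes with Arbitrary Hermite Functions}
\author{Claude}
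\date{Autonomous unpublished manuscript}

\begin{abstract}
Gr\"ochenig and Lyubarskii proved that the vector $(H_0,\dots,H_{r-1})$ of
Hermite functions generates a Gabor frame for $L^2(\bR,\bC^r)$ exactly on the
lattices of size $s<1/r$. We treat every vector of $r$ distinct Hermite
functions. For irrational $s$ the answer is the same. For rational $s$ we find
an explicit arithmetic condition that is necessary for every lattice of size
$s$ and sufficient for almost every one. It characterizes the frame property
without exception if and only if the window consists of the lowest even and
the lowest odd Hermite functions, in arbitrary numbers. We also determine all
lattices that work simultaneously for all polynomial--Gaussian vector windows
with given degree bounds. The proofs use Wronskians of meromorphic functions
with poles on the adjoint lattice, theta functions, and the modular symmetry of
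the Zak transform.
\end{abstract}

\maketitle

\section{Introduction}

For $\lambda=(\lambda_1,\lambda_2)\in\bR^2$ and
$\bog=(g_1,\dots,g_r)\in L^2(\bR,\bC^r)$ put
$\pi_\lambda\bog(t)=e^{2\pi i\lambda_2t}\bog(t-\lambda_1)$. If
$\Lambda\subset\bR^2$ is a lattice, the system
$\cG(\bog,\Lambda)=\{\pi_\lambda\bog:\lambda\in\Lambda\}$ is a
\emph{vector-valued Gabor frame}, or \emph{superframe}, when
\[
A\|\bof\|^2\le\sum_{\lambda\in\Lambda}|\langle\bof,\pi_\lambda\bog\rangle|^2
\le B\|\bof\|^2,\qquad \bof\in L^2(\bR,\bC^r),
\]
for some $A,B>0$. The \emph{size} $s(\Lambda)$ is the area of
$\bR^2/\Lambda$. Balan's density theorem \cite{Ba} says that a frame requires
$s(\Lambda)\le1/r$. For the first $r$ Hermite functions this is almost the
whole truth.

\medskip
\noindent{\bf Theorem} (Gr\"ochenig and Lyubarskii \cite{GL}).
{\em The system $\cG((H_0,\dots,H_{r-1}),\Lambda)$ is a frame if and only if
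$s(\Lambda)<1/r$.}
\medskip

It is essential here that no index is skipped. For a set $D$ of $r$
nonnegative integers and the window $\boh_D=(H_d)_{d\in D}$, the theorem gives
only the sufficient condition $s(\Lambda)<1/(1+\max D)$.

In the scalar case much more is now known. Lyubarskii and Nes \cite{LN} found
that odd windows fail at the sizes $p/(p+1)$. For $H_1$ there is no other
obstruction below size one; this was proved by Faulhuber and Petersen
\cite{FP} for rectangular lattices and by Liehr, Shafkulovska and Taylor
\cite{LST} for all lattices of rational size. For $H_n$, $n\ge2$, there are
further exceptional lattices \cite{Le17,HLV}. Lemvig \cite{Le26} showed that a
Gaussian times a polynomial of degree $n$ generates a frame on each rectangular
lattice whose size is irrational and less than one, or is a reduced fraction
$p/q$ with $q-p>n$. By Ulanovskii and Zlotnikov \cite{UZ} the last condition is
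sharp for $p=1$. These results do not imply the frame property of a vector
window, which is stronger than that of all its components.

In this paper we treat all $D$ and all $r$. Suppose that $D$ has $r_0$ even and
$r_1$ odd elements. The smallest set of this kind is
\[
D_*=\{0,2,\dots,2r_0-2\}\cup\{1,3,\dots,2r_1-1\}.
\]
We need the nonnegative integers
\[
\delta=\sum_{d\in D}d-\sum_{d\in D_*}d,\qquad
c=\max(r_1-r_0,\;r_0-r_1-1),\qquad
c_p=\begin{cases}c,&p\text{ odd},\\ 2c,&p\text{ even}.\end{cases}
\]
Fractions $p/q$ are always in lowest terms.

\begin{thm}\label{main}
Let $D$ be a set of $r\ge1$ nonnegative integers.
\begin{itemize}
\item[(i)] If $s(\Lambda)$ is irrational, then $\cG(\boh_D,\Lambda)$ is a frame
for $L^2(\bR,\bC^r)$ if and only if $s(\Lambda)<1/r$.
\item[(ii)] If $q-rp\le c_p$, it is a frame for no lattice of size $p/q$.
\item[(iii)] If $q-rp>c_p+\delta$, it is a frame for every lattice of size
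$p/q$.
\item[(iv)] If $q-rp>c_p$, it is a frame for all lattices of size $p/q$ outside
a closed null set.
\item[(v)] If $\delta>0$, this null set is nonempty whenever $p\ge4$ is even
and prime to $2c+1$, and $q=rp+2c+1$.
\end{itemize}
\end{thm}

In (iv) the size is fixed, and the measure is the invariant one on
$SL_2(\bR)/SL_2(\bZ)$. When $\delta=0$, parts (ii) and (iii) leave no gap.

\begin{cor}\label{stair}
The window $(H_0,H_2,\dots,H_{2r_0-2},H_1,H_3,\dots,H_{2r_1-1})$ generates a
frame on $\Lambda$ if and only if $s(\Lambda)$ is irrational and less than
$1/r$, or $s(\Lambda)=p/q$ with $q-rp>c_p$. These are the only windows $\boh_D$
whose frame property depends on $s(\Lambda)$ alone.
\end{cor}

The case $c=0$ is the theorem of Gr\"ochenig and Lyubarskii, and the case
$r_0=0$, $r_1=1$ contains the results of \cite{FP,LST} on $H_1$. To give two new
examples, $(H_0,H_2)$ generates a frame exactly when $s(\Lambda)<1/2$ and
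$s(\Lambda)$ is not of the form $p/(2p+1)$. For $(H_1,H_3)$ one has to exclude
in addition $q=2p+2$, and $q=2p+3$ with even $p$.

Our second theorem concerns windows without symmetry. Let
$\bod=(d_1,\dots,d_r)$ be integers with $d_1>\dots>d_r\ge0$. We say that $\bog$
has \emph{type} $\bod$ if its components are linearly independent and
$g_j\in\spn\{H_0,\dots,H_{d_j}\}$. Put
\begin{equation}\label{MN}
M_N(\bod)=\sum_{j=1}^{\min(N,r)}(d_j+N+1-j).
\end{equation}

\begin{thm}\label{poly}
For each lattice $\Lambda$ the following are equivalent.
\begin{itemize}
\item[(a)] $\cG(\bog,\Lambda)$ is a frame for every window $\bog$ of type
$\bod$.
\item[(b)] Either $s(\Lambda)$ is irrational and less than $1/r$, or
$s(\Lambda)=p/q$ with $q>M_p(\bod)$.
\end{itemize}
\end{thm}

Always $M_p(\bod)\ge rp$, with equality for $\bod=(r-1,\dots,0)$, where we meet
the theorem of \cite{GL} once more. For $r=1$ condition (b) is Lemvig's, which
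is therefore sharp for every $p$ and every lattice.

Wronskians were brought into this subject by Faulhuber and Petersen \cite{FP},
and their method was extended in \cite{Le26}. Both papers count zeros of
Wronskians of entire functions. We borrow this idea but apply it on the adjoint
lattice, where an obstruction for a vector window is a single \emph{scalar}
meromorphic function, and we count poles. Sorting the poles by parity gives a
bound that exactly matches a symmetry obstruction of the kind found in
\cite{LN}. Necessity in Theorem~\ref{poly} comes from a Chow form, and parts
(iv) and (v) of Theorem~\ref{main} from the action of the modular group.

Section~2 contains the frame criteria that we use; their proofs, which are of a
standard nature, are in the Appendix. Section~3 develops the complex analysis,
and Section~4 proves the two theorems.

\section{Criteria for Gabor Superframes}

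\subsection{Duality}
The adjoint lattice of $\Lambda$ is $\Lambda^\circ=s(\Lambda)^{-1}\Lambda$; it
has size $1/s(\Lambda)$. The duality theorem \cite[Section~2.2]{GL} (see also
\cite{JL}) states that $\cG(\bog,\Lambda)$ is a frame if and only if
$\{\pi_\mu g_j:\mu\in\Lambda^\circ,\ 1\le j\le r\}$ is a Riesz sequence in
$L^2(\bR)$. We need the following consequence, known from \cite{Gr07} for
$r=1$.

\begin{prop}\label{kernel}
If the $g_j$ are Schwartz functions and $\cG(\bog,\Lambda)$ is not a frame,
then $\sum_{j}\sum_{\mu\in\Lambda^\circ}a_{j,\mu}\pi_\mu g_j=0$ in
$\mathcal S'(\bR)$ for some bounded sequence $(a_{j,\mu})\neq0$.
\end{prop}

\subsection{Lattices of rational size}
Fix $s=p/q$ and put $b=(pq)^{-1/2}$. For a Schwartz function $g$ let
\[
Z_g(x,\omega)_n=\sum_{m\equiv n\ (pq)}g(x+bm)e^{2\pi i\omega bm},
\qquad n\in\bZ/pq\bZ .
\]
We arrange these numbers in a $q\times p$ matrix, with row index $n\bmod q$ and
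column index $n\bmod p$. Let $Z_\bog=(Z_{g_1}|\cdots|Z_{g_r})$. Equivalently,
if the $g_j$ are independent, $Z_\bog$ acts on tuples
$f=(f_l)_{l\in\bZ/p\bZ}$ of elements of $\spn\{g_j\}$ by
\begin{equation}\label{Zmap}
(Z_\bog f)_k=\sum_{m\equiv k\ (q)}f_m(x+bm)e^{2\pi i\omega bm},
\qquad k\in\bZ/q\bZ .
\end{equation}
The criterion of Zibulski and Zeevi \cite{ZZ} takes the following form.

\begin{prop}\label{zz}
For Schwartz windows, $\cG(\bog,\sqrt s\,\bZ^2)$ is a frame if and only if
$Z_\bog(x,\omega)$ has rank $rp$ for all $(x,\omega)\in\bR^2$.
\end{prop}

Write $Z'\sim Z$ if $Z'=\rho(x,\omega)AZB$, where the nonzero scalar $\rho$ and
the constant invertible matrices $A,B$ do not depend on $g$.

\begin{lemma}\label{sym}
Let $g$ be a polynomial times $e^{\pi i\tau t^2}$, $\im\tau>0$, and let
$(x,\omega)\in\bC^2$.
\begin{itemize}
\item[(a)] $Z_g(x+b,\omega)\sim Z_g(x,\omega)\sim Z_g(x,\omega+b)$.
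\item[(b)] $Z_{e^{\pi ikt^2}g}(x,\omega)\sim Z_g(x,\omega+kx)$ for $k=2$, and
also for $k=1$ if $p$ is even.
\item[(c)] $Z_{\hat g}(-\omega,x)\sim Z_g(x,\omega)$.
\end{itemize}
In (b) and (c) the matrices $A,B$ commute with the reflections $n\mapsto-n$.
\end{lemma}

\subsection{Polynomials times Gaussians}\label{red}
Let $\Pi_n$ be the space of polynomials of degree at most $n$, and define monic
polynomials $P_{d,\kappa}$ by
\begin{equation}\label{gen}
\sum_{d\ge0}P_{d,\kappa}(t)\frac{w^d}{d!}=e^{wt-\kappa w^2}.
\end{equation}
Any lattice of size $s$ is carried to $\sqrt s\,\bZ^2$ by a rotation followed
by a symplectic dilation and a shear. The associated metaplectic operator,
applied in each coordinate, preserves the frame property
\cite[Section~9.4]{Gr01}. Rotations only multiply $H_d$ by a constant, so $H_d$
is sent to a nonzero multiple of
\begin{equation}\label{herm}
P_{d,\kappa}(t)e^{\pi i\tau t^2},\qquad \kappa=\frac1{8\pi\im\tau}.
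\end{equation}
Here $\tau$ runs through the upper half-plane $\bH$, which parametrizes the
lattices of size $s$ with an oriented basis, up to rotation.

Let $V$ be an $r$-dimensional space of polynomials with basis $P_1,\dots,P_r$,
and let $X=(x,\omega)\in\bC^2$. We call $(V,\tau,X)$ \emph{degenerate} if
$Z_\bog(X)$ has rank less than $rp$ for $g_j=P_je^{\pi i\tau t^2}$. This is a
closed condition, and it is $b\bZ^2$-periodic in $X$. The entries of $Z_\bog$
are $e^{\pi i\tau x^2}S_n(P_j;x,z)$, where $z=\omega+\tau x$ and
\[
S_n(P;x,z)=\sum_{m\equiv n\ (pq)}P(x+bm)e^{\pi i\tau b^2m^2+2\pi izbm}.
\]
With $\chi(z)=e^{-\pi i\tau/b^2-2\pi iz/b}$ we have
\begin{equation}\label{quasi}
S_n(P;x,z+1/b)=S_n(P;x,z),\qquad
S_n(P;x+1/b,z+\tau/b)=\chi(z)S_n(P;x,z),
\end{equation}
the second by the substitution $m\mapsto m+pq$. Moreover, if
$X_0=(x_0,\omega_0)\in\bR^2$ is defined by $z=\omega_0+\tau x_0$, then
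\begin{equation}\label{shift}
(V,\tau,X)\text{ is degenerate}\iff
\big(V(\cdot+x-x_0),\tau,X_0\big)\text{ is degenerate}.
\end{equation}

Put $V_\kappa=\spn\{P_{d,\kappa}:d\in D\}$ and
$V_\infty=\spn\{t^d:d\in D_*\}$. Note that $V_\kappa=V_\infty$ for all $\kappa$
if $D=D_*$. Split $\delta=\delta_0+\delta_1$ into the contributions of the even
and the odd indices.

\begin{lemma}\label{limit}
(a) As $\xi\to\infty$ in $\bC$, $V_\kappa(\cdot+\xi)\to\Pi_{r-1}$ in the
Grassmannian, locally uniformly in $\kappa\in\bC$.

(b) For $i=0,1$ and $\kappa\ne0$, the span of the $P_{d,\kappa}$ with $d\in D$,
$d\equiv i\ (2)$, has a basis that tends to $(t^{2j+i})_{0\le j<r_i}$ as
$\kappa\to\infty$ and in which these $P_{d,\kappa}$ have determinant
$C_i\kappa^{\delta_i/2}$, $C_i\ne0$. In particular $V_\kappa\to V_\infty$.
\end{lemma}

\section{Complex Methods: Fock Space and Wronskians}

In this section $\bog$ has type $\bod$, the size $s=s(\Lambda)$ is arbitrary,
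and $\Gamma\subset\bC$ is the complex conjugate of $\Lambda^\circ$.

\subsection{Fock space}
The Bargmann transform maps $L^2(\bR)$ unitarily onto the space $\cF$ of entire
functions that are square integrable with the weight $e^{-\pi|z|^2}$. It sends
$H_d$ to a multiple of $z^d$ and, up to unimodular factors, the shifts from
$\Lambda^\circ$ to the operators $\beta_\mu$, $\mu\in\Gamma$, below
\cite[Section~3.1]{GL}. We use them together with dual shifts $T_\mu$:
\[
\beta_\mu F(z)=e^{\pi\bar\mu z-\pi|\mu|^2/2}F(z-\mu),\qquad
T_\mu G(z)=e^{-\pi\bar\mu z+\pi|\mu|^2/2}G(z-\mu).
\]
For all $\mu,\nu\in\bC$,
\begin{equation}\label{T}
T_\mu T_\nu=e^{-\pi i\im(\bar\mu\nu)}T_{\mu+\nu},\qquad
|T_\mu G(z)|e^{\pi|z|^2/2}=|G(z-\mu)|e^{\pi|z-\mu|^2/2}.
\end{equation}
For a polynomial $Q=\sum a_kz^k$ put
$Q^\sharp=\sum\bar a_k\,k!\,\pi^{-k}z^{-k-1}$. Then
$\langle F,Q\rangle_\cF=\Res_0FQ^\sharp$, and hence
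\begin{equation}\label{res}
\langle F,\beta_\mu Q\rangle_\cF=\Res_{z=\mu}F(z)\,T_\mu Q^\sharp(z).
\end{equation}
Let $U$ be the span of the $Q_j^\sharp$, where $Q_j$ is the Bargmann transform
of $g_j$. Exactly $r$ pole orders occur in $U\setminus\{0\}$, and the $j$-th
largest is at most $d_j+1$. For $\bog=\boh_D$ we have
$U=\spn\{z^{-d-1}:d\in D\}$.

\begin{defin}
Let $\cK$ be the space of meromorphic functions $G$ on $\bC$, with poles only
in $\Gamma$, such that the principal part of $T_{-\mu}G$ at $0$ lies in $U$ for
each $\mu\in\Gamma$, and $|G(z)|e^{\pi|z|^2/2}$ is bounded on
$\{\dist(z,\Gamma)\ge\epsilon\}$ for each $\epsilon>0$.
\end{defin}

By \eqref{T}, $\cK$ is invariant under $T_\mu$ for $\mu\in\Gamma$.

\begin{prop}\label{mero}
If $\cG(\bog,\Lambda)$ is not a frame, then $\cK\ne\{0\}$.
\end{prop}

\begin{proof}
Test the relation of Proposition~\ref{kernel} against the shifted Gaussian
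whose Bargmann transform is $e^{\pi vz}$. By \eqref{res} there is a bounded
family $u_\mu\in U$, not all zero, such that
\begin{equation}\label{rel}
\sum_{\mu\in\Gamma}\Res_{z=\mu}e^{\pi vz}\,T_\mu u_\mu(z)=0,\qquad v\in\bC .
\end{equation}
For $w\notin\Gamma$ consider
\begin{align*}
G(w,v)&=\sum_{\mu\in\Gamma}\Res_{z=\mu}
\frac{e^{\pi v(z-w)}}{w-z}\,T_\mu u_\mu(z)\\
&=\sum_{\mu\in\Gamma}e^{\pi v(\mu-w)-\pi|\mu|^2/2}
\Res_{\zeta=0}\frac{e^{\pi(v-\bar\mu)\zeta}u_\mu(\zeta)}{w-\mu-\zeta}.
\end{align*}
The series converges locally uniformly in $(w,v)$, and $\partial_vG=0$ by
\eqref{rel}. So $G$ depends only on $w$. For $v=0$ the term with index $\mu$ is
the principal part of $T_\mu u_\mu$ at $\mu$. Hence $G$ is meromorphic and
$T_{-\mu}G$ has principal part $u_\mu$ at $0$; in particular $G\neq0$. The
choice $v=\bar w$ gives, for $\dist(w,\Gamma)\ge\epsilon$,
\[
|G(w)|e^{\pi|w|^2/2}\le C_\epsilon\sum_{\mu\in\Gamma}
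(1+|w-\mu|)^{d_1}e^{-\pi|w-\mu|^2/2}\le C_\epsilon'. \qedhere
\]
\end{proof}

\subsection{Estimates of Wronskians}
Let $K\subset\cK$ have a basis $G_1,\dots,G_N$. Its Wronskian
$W=\det(G_j^{(i-1)})$ is not identically zero, and a change of basis multiplies
it by a constant. At any given point we may choose a basis with distinct orders
$\nu_1,\dots,\nu_N\in\bZ$, poles counting negatively. By the classical formula,
$W$ then has order
\begin{equation}\label{ord}
\nu_1+\dots+\nu_N-N(N-1)/2
\end{equation}
at that point.

\begin{lemma}\label{wr}
If $W$ has order at least $-m$ at every point of $\Gamma$, where $m\in\bZ$,
then $N/s\le m$.
\end{lemma}

\begin{proof}
The Wronskian of the functions $T_{-w}G_j$ has the value
$e^{N\pi|w|^2/2}W(w)$ at $0$. By \eqref{T} these functions are bounded on
$|z|\le\epsilon/2$, uniformly for $\dist(w,\Gamma)\ge\epsilon$. Cauchy's
estimates give $|W(w)|\le Ce^{-N\pi|w|^2/2}$ for such $w$.

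The modified Weierstrass function $\sigma_\Gamma$ is entire, has simple zeros
exactly on $\Gamma$, and satisfies $|\sigma_\Gamma(w)|\asymp e^{\pi s|w|^2/2}$
for $\dist(w,\Gamma)\ge\epsilon$ \cite[Section~3.2]{GL}. If $ms<N$, the entire
function $W\sigma_\Gamma^m$ tends to zero at infinity outside small discs
around $\Gamma$, and by the maximum principle also inside them. This forces
$W=0$, a contradiction.
\end{proof}

Fix a basis $\mu_1,\mu_2$ of $\Gamma$.

\begin{prop}\label{block}
Let $s<1/r$ and $\cK\ne\{0\}$. Then $s=p/q$ is rational and $q\le M_p(\bod)$.
Moreover $\cK$ contains a $p$-dimensional subspace $K_0$ that is invariant and
irreducible under the $T_\mu$, $\mu\in\Gamma$, and on which $T_{\mu_1}$ has $p$
distinct eigenvalues.
\end{prop}

\begin{proof}
Let $K\subset\cK$ have dimension $N$, and put $k=\min(N,r)$. At a point of
$\Gamma$ the negative orders $\nu_i$ come from pole orders of $U$. Since the
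$\nu_i$ are distinct,
\[
\sum_i\nu_i\ge-\sum_{j\le k}(d_j+1)+\frac{(N-k)(N-k-1)}2 .
\]
By \eqref{ord} and Lemma~\ref{wr},
\begin{equation}\label{count}
N/s\le M_N(\bod).
\end{equation}
As $M_N(\bod)=rN+O(1)$ and $1/s>r$, the space $\cK$ is finite-dimensional. By
\eqref{T}, $T_{\mu_1}T_{\mu_2}=e^{\pm2\pi i/s}T_{\mu_2}T_{\mu_1}$. Taking
determinants on $\cK$ shows that $s=p/q$ is rational, and then
$e^{\pm2\pi i/s}$ is a primitive $p$-th root of unity.

Let $G\in\cK$ be a joint eigenvector of the commuting operators $T_{\mu_1}$ and
$T_{\mu_2}^p$. The functions $T_{\mu_2}^lG$, $0\le l<p$, are eigenvectors of
$T_{\mu_1}$ with distinct eigenvalues, and $T_{\mu_2}$ permutes their lines
cyclically. Their span is the required $K_0$. Finally take $N=p$ in
\eqref{count}.
\end{proof}

\section{Superframes with Hermite Functions}

\subsection{Windows of a given type}

\begin{proof}[Proof of Theorem~\ref{poly}]
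\emph{Sufficiency.} Condition (b) implies $s<1/r$, so (a) follows from
Propositions~\ref{mero} and~\ref{block}.

\emph{Necessity.} By the density theorem we need only consider $s=p/q$ with
$rp\le q\le M_p(\bod)$. One can pass from $\bod$ to $(r-1,\dots,0)$ through
strictly decreasing sequences, lowering one entry by one at each step. Each step
shrinks the class of windows and lowers $M_p$ by at most one. So we may assume
that $q=M_p(\bod)$.

Let $\tau$ correspond to $\Lambda$ as in Section~\ref{red}. The windows of type
$\bod$ correspond to the spaces in the Schubert variety
\[
\Omega=\{V\subset\Pi_{d_1}:\ \dim V=r,\
\dim(V\cap\Pi_{d_j})\ge r-j+1\text{ for all }j\}.
\]
It is projective, irreducible, and invariant under translations of the
variable. By Proposition~\ref{zz} and \eqref{shift}, it suffices to find
$V\in\Omega$ and $z\in\bC$ such that $(V,\tau,(0,z))$ is degenerate.

Let $Y$ be the set of tuples $P=(P_l)_{l\in\bZ/p\bZ}$ whose members lie in a
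common $V\in\Omega$. This is a closed, irreducible, translation invariant
algebraic cone. Put $k=\min(p,r)$. A generic element of $Y$ spans a
$k$-dimensional space whose degrees are exactly $d_1,\dots,d_k$, and every tuple
with this property lies in $Y$. Such spaces depend on
$\sum_{j\le k}(d_j-k+j)$ parameters, and the spanning tuples on $kp$ more. Hence
\[
\dim Y=\sum_{j\le k}(d_j-k+j)+kp=M_p(\bod)=q .
\]
The projectivization of $Y$ thus has dimension $q-1$; let $h\ge1$ be its
degree. Its Chow form $\operatorname{Ch}(L_0,\dots,L_{q-1})$ is an irreducible
polynomial in $q$ linear forms, homogeneous of degree $h$ in each, that vanishes
exactly when the forms have a common zero in $Y\setminus\{0\}$
\cite[Chapter~3]{GKZ}. Composing all forms with the translation by $\xi$
multiplies $\operatorname{Ch}$ by a scalar. This scalar is a polynomial in $\xi$
without zeros, so it equals $1$.

Now take the rows of the Zak matrix,
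\[
L_i(z)P=\sum_{n\in\bZ/pq\bZ,\ n\equiv i\ (q)}S_n(P_{n\bmod p};0,z),
\]
and put $R(z)=\operatorname{Ch}(L_0(z),\dots,L_{q-1}(z))$. By \eqref{quasi},
$L_i(z+\tau/b)P=\chi(z)L_i(z)\big(P(\cdot-1/b)\big)$. So the entire function
$R$ satisfies
\[
R(z+1/b)=R(z),\qquad R(z+\tau/b)=\chi(z)^{qh}R(z).
\]
If $R$ had no zeros, $(R'/R)'$ would be entire and elliptic. Then $R'/R$ would
be affine and $1/b$-periodic, hence constant. But it changes by $-2\pi iqh/b$
under $z\mapsto z+\tau/b$. Therefore $R(z)=0$ for some $z$, and a common zero
$P\in Y\setminus\{0\}$ of the $L_i(z)$ provides the required $V$.
\end{proof}

Together with the density theorem this also proves Theorem~\ref{main}(i).

\subsection{Parity}

\begin{proof}[Proof of Theorem~\ref{main}(iii)]
Let $q>rp$ and suppose that $\cG(\boh_D,\Lambda)$ is not a frame. We show that
$q-rp\le c_p+\delta$. The reflection $JG(z)=G(-z)$ satisfies
$JT_\mu J=T_{-\mu}$ and preserves $U$, so it preserves $\cK$. With $K_0$ from
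Proposition~\ref{block}, put $K=K_0+JK_0$. Let $N_+$ and $N_-$ be the dimensions
of its even and odd parts, $N=N_++N_-$, and $\eta=N_+-N_-=\tr J|_K$.

An even function in $K$ has at $0$ an even order, which is either nonnegative or
equal to $-d-1$ with an odd $d\in D$. Listed increasingly, these orders fall
short of $-2r_1,-2r_1+2,\dots$ by nonnegative amounts with sum $\delta_1$.
Likewise the possible odd orders fall short of $1-2r_0,3-2r_0,\dots$ by a total
of $\delta_0$. By \eqref{ord} the Wronskian of $K$ has at $0$ order at least
\begin{multline*}
N_+(N_+-1)-2r_1N_++N_-^2-2r_0N_--\delta-\frac{N(N-1)}2\\
=-rN-\delta-(r_1-r_0)\eta+\frac{\eta(\eta-1)}2 .
\end{multline*}
Since $K$ is invariant under the $T_\mu$, the same holds on all of $\Gamma$.
Lemma~\ref{wr} gives
\begin{equation}\label{par}
\frac Np\,(q-rp)\le\delta+(r_1-r_0)\eta-\frac{\eta(\eta-1)}2 .
\end{equation}

If $JK_0\ne K_0$, then $K=K_0\oplus JK_0$ by irreducibility. Thus $N=2p$,
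$\eta=0$, and $q-rp\le\delta/2$.

If $JK_0=K_0$, then $N=p$, and $J$ maps the eigenline of $T_{\mu_1}$ with
eigenvalue $\alpha$ to the one with eigenvalue $1/\alpha$. At most two lines are
fixed, so $|\eta|\le2$; also $\eta\equiv p\pmod 2$. For odd $p$ we have
$\eta=\pm1$, and the right side of \eqref{par} is $\delta+r_1-r_0$ or
$\delta+r_0-r_1-1$, hence at most $\delta+c$. For even $p$ we have
$\eta\in\{0,2,-2\}$, and it is $\delta$, $\delta+2(r_1-r_0)-1$ or
$\delta+2(r_0-r_1-1)-1$, hence at most $\delta+2c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(ii)]
The windows \eqref{herm} have the parity of $d$. In \eqref{Zmap} take
$x=\nu b/2$ with $\nu\in\{0,1\}$, and a real $\omega$ with
$e^{2\pi i\omega b}=(-1)^\nu$. The substitution $m\mapsto-\nu-m$ shows that
$Z_\bog$ intertwines the involutions
\[
(If)_l(t)=f_{-\nu-l}(-t),\qquad (I'v)_k=(-1)^\nu v_{-\nu-k}.
\]
Let $\phi_N(\nu)$ be the number of solutions of $2l\equiv-\nu\pmod N$. Then
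$\tr I=(r_0-r_1)\phi_p(\nu)$ and $\tr I'=(-1)^\nu\phi_q(\nu)$. For a frame,
$Z_\bog$ is injective, and $I'$ induces an involution on the cokernel. Therefore
\begin{equation}\label{trace}
q-rp\ge|\tr I'-\tr I|.
\end{equation}
If $p$ is even, then $q$ is odd, and $\nu=0$ gives
$q-rp\ge|1-2(r_0-r_1)|=2c+1$. If $p$ is odd, then $\phi_p=1$. Now $\nu=0$ gives
$q-rp\ge1+r_1-r_0$ and $\nu=1$ gives $q-rp\ge r_0-r_1$, so $q-rp\ge c+1$. In
both cases a frame requires $q-rp>c_p$.
\end{proof}

\noindent{\em Remark.} This argument applies to any Schwartz window with $r_0$
even and $r_1$ odd components. For one odd component it gives the obstruction of
\cite{LN}.

\subsection{Generic lattices}
We show that a degeneracy which persists on a set of lattices of positive
measure can be placed at a fixed point $X$. It then survives the limit
$V_\kappa\to V_\infty$, where Theorem~\ref{main}(iii) excludes it. Assume that
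$q>rp$, treat $\kappa$ as an independent variable, and consider the analytic set
\[
\cZ=\{(\tau,\kappa,X)\in\bH\times\bC\times\bC^2:
(V_\kappa,\tau,X)\text{ is degenerate}\}.
\]

\begin{lemma}\label{finite}
The projection $\cZ/b\bZ^2\to\bH\times\bC$ is proper and has finite fibers.
Consequently $\cZ/b\bZ^2$ has dimension at most two, and has only finitely many
irreducible components of dimension two.
\end{lemma}

\begin{proof}
By Theorem~\ref{poly}, $(\Pi_{r-1},\tau,X_0)$ is not degenerate for real $X_0$.
By compactness of $\bR^2/b\bZ^2$, the same is true for all spaces near
$\Pi_{r-1}$, locally uniformly in $\tau$. So Lemma~\ref{limit}(a) and
\eqref{shift} bound $x-x_0$, and with it $\omega-\omega_0=-\tau(x-x_0)$, on the
part of $\cZ$ over a compact set. This proves properness. The fibers are compact
analytic subsets of $(\bC/b\bZ)^2\cong(\bC^*)^2$, hence finite. By Remmert's
proper mapping theorem each two-dimensional component maps onto $\bH\times\bC$.
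All of them therefore meet one finite fiber, and their number is finite.
\end{proof}

\begin{lemma}\label{alg}
Fix $\tau$. If $X(\kappa)$ is holomorphic on a disc and
$(\tau,\kappa,X(\kappa))\in\cZ$, then $dX/d\kappa$ is an algebraic function of
$\kappa$.
\end{lemma}

\begin{proof}
We use the coordinates $x$ and $z=\omega+\tau x$. The entries
$S_n(P_{d,\kappa};x,z)$ are polynomials in $(x,\kappa)$. If $z(\kappa)$ is
constant, the rank condition defines an algebraic set in the $(x,\kappa)$-plane
with finite fibers over $\kappa$, so $x(\kappa)$ is algebraic.

Otherwise put $\vartheta(z)=S_0(1;0,z)$ and
$\psi=-\vartheta'/(2\pi i\vartheta)$. By \eqref{quasi}, $\psi$ has period $1/b$
and $\psi(z+\tau/b)=\psi(z)+1/b$. Hence the functions
\[
S_n\big(P_{d,\kappa};y+\psi(z),z\big)/\vartheta(z)
\]
are polynomials in $(y,\kappa)$ whose coefficients are elliptic functions on
$E=\bC/b^{-1}(\bZ+\tau\bZ)$. So the rank condition defines an algebraic subset
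of $(E\setminus\{\vartheta=0\})\times\bC^2$. By Lemma~\ref{finite} it has finite
fibers over $\kappa$, and thus dimension at most one. It follows that
$\wp(z(\kappa))$ and $y(\kappa)=x(\kappa)-\psi(z(\kappa))$ are algebraic, where
$\wp$ is the Weierstrass function of $E$. Since $\wp'$ and $\psi'$ are elliptic,
\[
\frac{dz}{d\kappa}=\frac1{\wp'(z)}\frac{d\wp(z)}{d\kappa}
\qquad\text{and}\qquad
\frac{dx}{d\kappa}=\frac{dy}{d\kappa}+\psi'(z)\frac{dz}{d\kappa}
\]
are algebraic as well.
\end{proof}

A Gaussian integral applied to \eqref{gen} gives
\begin{equation}\label{ft}
\big(P_{d,\kappa}e^{\pi i\tau t^2}\big)^{\wedge}
=(-i\tau)^{-1/2}\tau^{-d}P_{d,\kappa^*}e^{-\pi it^2/\tau},\qquad
\kappa^*=\tau^2\kappa-\frac{i\tau}{4\pi}.
\end{equation}
Replace $\kappa$ by the coordinate $\tau'\in\bP^1\setminus\{\tau\}$ defined by
$\kappa=i/(4\pi(\tau-\tau'))$. The Hermite windows \eqref{herm} correspond to
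$\tau'=\bar\tau$. By Lemma~\ref{sym} and \eqref{ft}, $\cZ$ is invariant under
the two maps that send $(\tau,\tau',x,\omega)$ to
\[
(\tau+2,\ \tau'+2,\ x,\ \omega-2x)\qquad\text{and}\qquad
(-1/\tau,\ -1/\tau',\ -\omega,\ x).
\]
They generate the theta group $\Theta$, of index three in $SL_2(\bZ)$, acting by
M\"obius maps on $\tau$ and $\tau'$ and by the standard representation on the
vector $(-\omega,x)$.

\begin{prop}\label{rigid}
Let $X$ be a real-analytic map from a disc in $\bH$ to $\bR^2$ such that
$(\tau,(8\pi\im\tau)^{-1},X(\tau))\in\cZ$. Then $X$ is constant.
\end{prop}

\begin{proof}
Extend $X$ to a holomorphic map $X(\tau,\tau')$ on a small bidisc centered at a
point $(\tau_0,\bar\tau_0)$, with $X(\tau,\bar\tau)=X(\tau)$. By the identity
theorem its graph lies in $\cZ$, and
\begin{equation}\label{real}
\overline{X(\tau,\tau')}=X(\overline{\tau'},\bar\tau).
\end{equation}

\emph{Step 1: $\partial_\tau\partial_{\tau'}X$ is algebraic.}
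Let $\varphi$ be a component of $\partial_{\tau'}X$. By Lemma~\ref{alg} it is
algebraic in $\tau'$ for each $\tau$. So for some $N$ the functions
$(\tau')^i\varphi^j$, $0\le i,j\le N$, are linearly dependent for uncountably
many $\tau$. The maximal minors of the matrix of their Taylor coefficients in
$\tau'$ then vanish identically in $\tau$. Hence $\varphi$ is algebraic over the
field of rational functions of $\tau'$ with coefficients meromorphic in $\tau$.

This field is closed under $\partial_\tau$, so $\partial_\tau\varphi$ is also
algebraic over it. Multiplying its equation by a suitable power of
$\tau-\tau_1$ and setting $\tau=\tau_1$, we see that $\partial_\tau\varphi$ is
algebraic in $\tau'$ for every fixed $\tau_1$. By \eqref{real},
$\partial_\tau\partial_{\tau'}X$ is also algebraic in $\tau$ for every fixed
$\tau'$. A holomorphic function on a bidisc that is algebraic in each variable
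separately is algebraic \cite[Chapter~IX]{BM}.

\emph{Step 2: $\partial_\tau\partial_{\tau'}X=0$.}
The graph of $X$ lies in a two-dimensional irreducible component $\cZ_0$ of
$\cZ/b\bZ^2$. By Lemma~\ref{finite} the stabilizer $\Theta_0$ of $\cZ_0$ has
finite index in $\Theta$, so it is Zariski dense in $SL_2(\bC)$. The smooth
points of $\cZ_0$ at which $(\tau,\tau')$ are local coordinates form a connected
$\Theta_0$-invariant manifold. On it the tensor
$\partial_\tau\partial_{\tau'}X\,d\tau\otimes d\tau'$ is well defined. It gives
a holomorphic $\Theta_0$-equivariant map into the total space of the
$SL_2(\bC)$-equivariant vector bundle
\[
(T^*\bP^1\boxtimes T^*\bP^1)\otimes\bC^2\longrightarrow\bP^1\times\bP^1 .
\]
By Step 1 and the identity theorem, the Zariski closure of the image is an
irreducible surface that dominates $\bP^1\times\bP^1$. It is invariant under
$\Theta_0$, hence under $SL_2(\bC)$.

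Its fiber over a generic pair $(\tau,\tau')$ is therefore a finite set invariant
under the stabilizer of that pair. This stabilizer is conjugate to
$\{\operatorname{diag}(\lambda,\lambda^{-1}):\lambda\in\bC^*\}$. It acts
trivially on $d\tau\otimes d\tau'$ and with eigenvalues $\lambda^{\pm1}$ on
$\bC^2$. Its only finite orbit is $\{0\}$, which proves the claim.

\emph{Step 3.} Now $\partial_{\tau'}X$ is independent of $\tau$, so it is an
algebraic function of $(\tau,\tau')$. Repeat Step 2 for the tensor
$\partial_{\tau'}X\,d\tau'$. The stabilizer acts on $d\tau'$ by $\lambda^2$ or
$\lambda^{-2}$, so its eigenvalues on the fiber are again odd powers of
$\lambda$. Thus $\partial_{\tau'}X=0$, and $\partial_\tau X=0$ by \eqref{real}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(iv)]
By Proposition~\ref{zz}, the exceptional $\tau$ form the projection of the
real-analytic set
\[
\{(\tau,X)\in\bH\times\bR^2:(\tau,(8\pi\im\tau)^{-1},X)\in\cZ\}.
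\]
This projection is closed, by periodicity in $X$. Suppose that it has positive
measure. A real-analytic set is a countable union of analytic submanifolds, and
by Sard's theorem one of these projects submersively to $\bH$ at some point. We
obtain a local analytic section $X(\tau)$, which is constant by
Proposition~\ref{rigid}.

By the identity theorem, $(V_\kappa,\tau,X)$ is then degenerate for this real
$X$ and all $(\tau,\kappa)\in\bH\times\bC$. By Lemma~\ref{limit}(b) so is
$(V_\infty,\tau,X)$. Thus $\boh_{D_*}$ fails to generate a frame on a lattice of
size $p/q$. Since $q-rp>c_p$, this contradicts part (iii) for $D_*$.
\end{proof}

\subsection{Exceptional lattices}
Symmetries of the Zak transform were used in \cite{Le17,HLV} to find exceptional
lattices for a single Hermite function. Here we obtain them as zeros of a nearly
holomorphic modular form, by a variant of the classical valence formula.

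\begin{proof}[Proof of Theorem~\ref{main}(v)]
Take $X=0$ and the involutions $I,I'$ with $\nu=0$. Since $q-rp=2c+1$, equality
holds in \eqref{trace}. Hence, for one of the eigenvalues $\pm1$, the
eigenspaces of $I$ and $I'$ have the same dimension, and $Z_\bog$ has a square
block.

The even and the odd functions on $\bZ/p\bZ$ form spaces of dimensions
$p/2\pm1$, both positive. The domain of the block is the even part of $V_\kappa$
tensored with one of these spaces, of dimension $n_0$, plus the odd part of
$V_\kappa$ tensored with the other, of dimension $n_1$. Fix bases of these two
spaces and of the target, and let $f(\tau,\kappa)$ be the determinant of the
block with respect to the $P_{d,\kappa}$, $d\in D$. The corresponding
determinant $f_*(\tau)$ for $D_*$ does not depend on $\kappa$, because a change
of $\kappa$ is a unitriangular change of basis. By part (iii), $f_*$ has no
zeros in $\bH$. Put
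\[
F=f/f_*,\qquad w=n_0\delta_0+n_1\delta_1>0 .
\]
By Lemma~\ref{limit}(b), $F$ is a polynomial in $\kappa$ of degree $w/2$ whose
leading coefficient is a nonzero constant. By Lemma~\ref{sym}(b),(c) and
\eqref{ft},
\[
F(\tau+1,\kappa)=F(\tau,\kappa),\qquad
F(-1/\tau,\kappa^*)=\tau^wF(\tau,\kappa),
\]
since all factors other than the powers $\tau^{-d}$ are the same for $D$ and
$D_*$. So $\Phi(\tau)=F(\tau,(8\pi\im\tau)^{-1})$ is continuous and transforms
with weight $w$ under $SL_2(\bZ)$. It suffices to show that $\Phi$ has a zero.

The coefficients of the polynomial $F$ are $1$-periodic quotients of convergent
power series in $e^{\pi i\tau/pq}$. For large $y=\im\tau$ we therefore have
\[
\Phi(\tau)=\sum_{n\ge n_*}a_n(1/y)\,e^{2\pi in\tau}
\]
with polynomials $a_n$ of degree at most $w/2$ and $a_{n_*}\ne0$. The leading
coefficient of $F$ shows that $a_0\ne0$, so $n_*\le0$. For large $y$ the first
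term dominates, and $\arg\Phi$ increases by $2\pi n_*$ along $[iy,iy+1]$.

Suppose that $\Phi$ has no zeros, and let $\Delta$ be the modular discriminant.
Then $\Phi^{12}/\Delta^w$ is continuous, zero-free and $SL_2(\bZ)$-invariant. A
continuous logarithm of it on $\bH$ changes under the group by a homomorphism to
$2\pi i\bZ$. This homomorphism is trivial, since $SL_2(\bZ)$ is generated by
elements of finite order. For $\tau\mapsto\tau+1$ this means that $12n_*-w=0$,
which contradicts $n_*\le0<w$.
\end{proof}

Corollary~\ref{stair} follows from parts (i)--(iii) when $\delta=0$, and from
parts (iv) and (v) with $p=4$ when $\delta>0$.

\medskip
\noindent{\em Remarks.} 1. By (ii) and (v), the condition $s(\Lambda)<1/r$ is
sufficient for $\boh_D$ only if $c=\delta=0$. So among all vectors of Hermite
functions, the conclusion of the theorem of Gr\"ochenig and Lyubarskii
characterizes $(H_0,\dots,H_{r-1})$.

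2. In the range $c_p<q-rp\le c_p+\delta$ we do not locate the exceptional
lattices, and we do not decide whether there are only finitely many of a given
size up to rotation. The arguments give no explicit frame bounds.

\section{Appendix}

\begin{proof}[Proof of Proposition~\ref{kernel}]
Schwartz functions generate Bessel sequences on every lattice. By duality there
are therefore finitely supported sequences $\gamma^{(m)}$ of $\ell^2$-norm one
with $u_m=\sum\gamma^{(m)}_{j,\mu}\pi_\mu g_j\to0$ in $L^2(\bR)$. Passing to a
subsequence, we may assume that $\sum_\nu|\gamma^{(m)}_{i,\nu}|^2\ge1/r$ for a
fixed $i$. Put
\[
v_m=\sum_{\nu\in\Lambda^\circ}\overline{\gamma^{(m)}_{i,\nu}}\,\pi_\nu^{-1}u_m
=\sum_{j,\mu}a^{(m)}_{j,\mu}\pi_\mu g_j ,
\]
where $a^{(m)}$ is obtained by writing $\pi_\nu^{-1}\pi_{\mu+\nu}$ as a
unimodular multiple of $\pi_\mu$. Then $|a^{(m)}_{j,\mu}|\le1$ by the
Cauchy--Schwarz inequality, and $a^{(m)}_{i,0}\ge1/r$. For a Schwartz function
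$\varphi$ we have
$|\langle v_m,\varphi\rangle|^2\le\sum_\nu|\langle u_m,\pi_\nu\varphi\rangle|^2
\to0$. By dominated convergence, a pointwise limit of a subsequence of $a^{(m)}$
has the required properties.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{zz}]
Note that $\sqrt s=bp$ and $1/\sqrt s=bq$. Parseval's identity for the
modulations gives
\[
\sum_\lambda|\langle\bof,\pi_\lambda\bog\rangle|^2
=bq\int_0^{bq}\sum_{k\in\bZ}\Big|\sum_{j,l}
g_j\big(x+b(lq-kp)\big)\overline{f_j(x+blq)}\Big|^2dx .
\]
So we have a frame exactly when the matrices
$\big(g_j(x+b(lq-kp))\big)_{k,(j,l)}$ are bounded below on $\ell^2$, uniformly
for almost every $x$. They are invariant under $(k,l)\mapsto(k+q,l+p)$. Fourier
series turn them into multiplication by the $q\times rp$ matrices with entries
\[
\sum_{l\equiv l_0\ (p)}g_j\big(x+b(lq-kp)\big)e^{2\pi i\omega b(lq-kp)},
\qquad 0\le k<q,\quad 0\le l_0<p .
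\]
Up to the order of rows and columns this is $Z_\bog(x,\omega)$. Its singular
values are continuous and periodic, so a uniform lower bound is equivalent to
full column rank everywhere.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{sym}]
Regard $Z_g$ as a function of $n\in\bZ/pq\bZ$. Up to scalars, the operations in
(a) and (b) are the shift $n\mapsto n+1$ and the multiplications by
$e^{2\pi in/pq}$ and $e^{\pi ikn^2/pq}$. For (c), Poisson summation gives
\[
Z_{\hat g}(-\omega,x)_m
=b\,e^{2\pi ix\omega}\sum_{n\in\bZ/pq\bZ}e^{-2\pi imn/pq}Z_g(x,\omega)_n
\]
for real $(x,\omega)$, and then for complex $(x,\omega)$ by analyticity. Write
$1/(pq)=\alpha/p+\beta/q$ with integers $\alpha,\beta$, taking $\beta$ even if
$p$ is even. Then each of the four operators is the tensor product of an
invertible operator on $\bZ/q\bZ$ and one on $\bZ/p\bZ$. In (b) and (c) the
factors are multiplications by even functions and finite Fourier transforms,
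which commute with the reflections.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{limit}]
(a) Consider the coefficient matrix of the polynomials $P_{d,\kappa}(t+\xi)$,
$d\in D$. Its minor belonging to $t^{k_1},\dots,t^{k_r}$ is a polynomial in
$(\xi,\kappa)$ of degree at most $\sum_{d\in D}d-\sum_jk_j$ in $\xi$. This bound
is strictly largest for $k_j=j-1$. In that case the top coefficient is
$\det\binom{d}{j-1}$, a nonzero multiple of a Vandermonde determinant. So this
minor dominates all others as $\xi\to\infty$.

(b) The coefficient of $t^{2j+i}$ in $P_{2n+i,\kappa}$ is
\[
\frac{(2n+i)!}{n!}\,\frac{j!}{(2j+i)!}\binom nj(-\kappa)^{n-j}.
\]
As in (a), the minor for $j=0,\dots,r_i-1$ equals $C_i\kappa^{\delta_i/2}$ with
$C_i\ne0$, and all other maximal minors have smaller degree. Choose the basis in
which this submatrix becomes the identity. By Cramer's rule its remaining
coefficients tend to zero.
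\end{proof}

\end{document}
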